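\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmI}{Theorem I}
\newtheorem*{thmII}{Theorem II}
\newtheorem*{thmIII}{Theorem III}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\gl}{\mathfrak{l}}
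\newcommand{\gi}{\mathfrak{i}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gal}{Gal}

\title[$p$-rational CM fields of arbitrary degree]{On $p$-rational CM fields of arbitrary degree and Greenberg's generalized conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\ge 5$ be a prime and let $n\ge 2$. We prove that there are infinitely many CM fields of degree $2n$, with the largest possible Galois group, in which $p$ splits completely and whose class number is prime to $p$. The fields obtained are $p$-rational and satisfy Greenberg's generalized conjecture. Their real subfields are found through a modular form built from Dedekind zeta values of degree $n$. This part of the construction also applies to $p=2$ and $p=3$.
\end{abstract}

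\maketitle
\tableofcontents

\section{Introduction}

The Cohen--Lenstra--Martinet heuristics predict that a given odd prime $p$ is prime to the class numbers of many number fields of each degree. Several questions of Iwasawa theory call for totally complex fields with this property.

A number field $M$ is called \emph{$p$-rational} if the Galois group $G_p(M)$ of its maximal pro-$p$ extension unramified outside $p$ is a free pro-$p$ group. Greenberg \cite{Gre16} used totally complex $p$-rational fields to construct Galois representations with open image. \emph{Greenberg's generalized conjecture} \cite{Gre01} concerns the compositum $\widetilde M$ of all $\Z_p$-extensions of $M$. It asserts that the Galois group of the maximal unramified abelian pro-$p$ extension of $\widetilde M$ is pseudo-null over $\Z_p[[\Gal(\widetilde M/M)]]$.

In degree two, infinitely many examples are known.

\begin{fact}[Hartung \cite{Har}, Minardi \cite{Min}]
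For each prime $p\ge5$, infinitely many imaginary quadratic fields have class number prime to $p$. Such fields are $p$-rational and satisfy Greenberg's generalized conjecture.
\end{fact}

Local conditions were added to Hartung's theorem by Bruinier \cite{Bru} and Wiles \cite{Wil}, among others. In higher degree one has the following criterion.

\begin{fact}[Fujii \cite{Fuj}]\label{fujii}
Let $M$ be a CM field of degree at least $4$ with maximal real subfield $F$, and let $p$ be an odd prime which splits completely in $M$. Assume that $p\nmid h_M$, that Leopoldt's conjecture holds for $(F,p)$, and that the invariants $\lambda,\mu,\nu$ of the cyclotomic $\Z_p$-extension of $F$ vanish. Then Greenberg's generalized conjecture holds for $(M,p)$.
\end{fact}

To find such fields for prescribed $p$ and prescribed degree, one has to control both $F$ and the quotient $h_M/h_F$.

For the first task, Ono \cite{Ono} and Byeon \cite{Bye} treated real quadratic fields by means of Cohen's Eisenstein series. In large degree, the counting methods concern the prime $2$ (see \cite{HSV}). For the second task, Naito \cite{Nai} obtained CM extensions with $p\nmid h_M/h_F$ under an indivisibility hypothesis on $\zeta_F(-1)$; see \cite{Hoa} for recent work in this direction. That hypothesis does not follow from the conditions on $F$ in Fact \ref{fujii}. Explicit $p$-rational biquadratic fields are given in \cite{BM}, and further examples and heuristics in \cite{BR}.

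Our main result solves the existence problem in every degree.

\begin{thm}\label{main}
Let $p\ge5$ be a prime and $n\ge2$ an integer. There are infinitely many CM fields $M$ of degree $2n$ with the following properties.
\begin{enumerate}
\item[(i)] The prime $p$ splits completely in $M$, and the Galois closure of $M$ has group $\{\pm1\}^n\rtimes\mathfrak S_n$.
\item[(ii)] The class number of $M$ is prime to $p$.
\item[(iii)] The group $G_p(M)$ is free pro-$p$ of rank $n+1$.
\item[(iv)] Greenberg's generalized conjecture holds for $(M,p)$.
\end{enumerate}
\end{thm}

The proof has two parts. In the first (Theorem \ref{real}), we attach to monic real-rooted polynomials $f$ of degree $n$ a modular form whose coefficients involve the values $\zeta_{\Q[x]/(f)}(1-k)$. At one cusp only irreducible polynomials occur. At another cusp, one coefficient comes from the single algebra $F'\times\Q$, where $F'$ has degree $n-1$. The $q$-expansion principle then allows an induction on $n$. For $k$ close to $0$ in the $p$-adic weight space, the zeta value determines the valuation of the class number times the $p$-adic regulator.

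In the second part (Theorem \ref{cm}), we use Ramakrishna's auxiliary primes \cite{Ram,KR} to produce a Hilbert eigenform congruent to no other form in its space. Some Hecke operator then has unit trace, and the trace formula yields the required quadratic extension. No condition on $\zeta_F(-1)$ is needed.

Several of the techniques have earlier sources. The use of trace formulas and of the $q$-expansion principle for indivisibility goes back to the papers cited above. Our modular form generalizes Cohen's series \cite{Coh}. It is a Lie algebra version of the integral of Jacquet--Zagier \cite{JZ}, and its unramified factors are the zeta functions of orders studied by Yun \cite{Yun}. The test function at infinity follows Kudla--Millson \cite{KM} and Mihatsch--Sankaran--Yang \cite{MSY}.

\begin{rem}
We do not prove Theorem \ref{main} for $p=2,3$. What the method gives for these primes is stated in \S5. Fields having both real and complex places are not treated.
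\end{rem}

\begin{notation}
We fix an embedding $\overline\Q\hookrightarrow\overline\Q_p$ and normalize $v_p(p)=1$. For a number field $F$, we write $h_F$, $D_F$ and $G_F$ for its class number, discriminant and absolute Galois group. If $F$ is totally real, $R_p(F)$ is its $p$-adic regulator and $F_\infty$ is its cyclotomic $\Z_p$-extension.

The spaces of real symmetric and alternating matrices of size $n$ are $\Sym_n$ and $\Alt_n$. We decompose $X\in\Mat_n(\R)$ accordingly as $X=X_++X_-$, and put $|X|^2=\tr({}^tXX)$. Thus $\tr X^2=|X_+|^2-|X_-|^2$. We put $d=n(n-1)/2$, $e(z)=\exp(2\pi\sqrt{-1}z)$ and $q=e(\tau)$. For a monic polynomial $f$, the sum of the squares of its roots is $s_2(f)$. The letter $c$ denotes a non-zero constant which may change from line to line.
\end{notation}

\section{Preliminaries}

\subsection{$p$-adic zeta functions}

Here $p$ is any prime and $\ell\neq p$ is an odd prime. For a product $A$ of totally real fields and an even integer $k\ge2$, put
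\[
Z_k(A):=\zeta_A(1-k)\prod_{\gl\mid\ell}(1-N\gl^{\,k})\in\Q^\times .
\]

\begin{thmI}[Deligne--Ribet \cite{DRi}, Colmez \cite{Col}]
Let $F$ be a totally real field of degree $n$ in which $\ell$ is totally ramified. There is a $\Z_p$-valued measure $\mu$ on $\Z_p^\times$ such that
\[
\int x^k\,d\mu=Z_k(F)\prod_{\gp\mid p}(1-N\gp^{k-1})
\]
for all even $k\ge2$. Its total mass is
\[
\pm\log_p(\ell)\,\frac{2^{n-1}h_FR_p(F)}{\sqrt{D_F}}\prod_{\gp\mid p}(1-N\gp^{-1}).
\]
\end{thmI}

Recall that $\log_p\Z_p^\times=2p\Z_p$.

\begin{defn}
A totally real field $F$ of degree $n$ is \emph{$p$-minimal} if $p$ splits completely in $F$, $p\nmid h_F$, and the $p$-adic logarithms of the units of $F$ span the $\Z_p$-module $\{(x_i)\in(2p\Z_p)^n\mid\sum x_i=0\}$.

The prime $\ell$ is \emph{admissible} if it is a primitive root modulo $p^2$ (for odd $p$), or if $\ell\equiv3\pmod 8$ (for $p=2$).
\end{defn}

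\begin{lem}\label{crit}
Let $\ell$ be admissible and $k=(p-1)p^{2n}$. Let $F$ be a totally real field of degree $n$ in which $p$ splits completely and $\ell$ is totally ramified. If $v_p(Z_k(F))\le(2n-1)v_p(2)$, then $F$ is $p$-minimal.
\end{lem}

\begin{proof}
We have $x^k\equiv1\pmod{p^{2n}}$ on $\Z_p^\times$. Hence the total mass of $\mu$ has the same valuation as $Z_k(F)$. Since $v_p(\log_p\ell)=v_p(2p)$, Theorem I gives
\[
v_p(h_F)+v_p(R_p(F))\le(n-1)v_p(2p).
\]
The regulator is a determinant of size $n-1$ with entries in $2p\Z_p$. So $p\nmid h_F$ and $R_p(F)/(2p)^{n-1}$ is a unit, which is the assertion.
\end{proof}

\begin{lem}\label{layers}
If $F$ is $p$-minimal, then Leopoldt's conjecture holds for $(F,p)$, and every finite layer of $F_\infty/F$ has class number prime to $p$.
\end{lem}

\begin{proof}
The first assertion holds because $R_p(F)\ne0$.

Let $L$ be the maximal abelian pro-$p$ extension of $F$ which is unramified over $F_\infty$. The inertia groups of $L/F$ above $p$ embed in $\Gal(F_\infty/F)$, so they are torsion-free. They generate $\Gal(L/F)$ because $p\nmid h_F$. By class field theory, $\Gal(L/F)$ is a quotient of $(2p\Z_p)^n$ modulo the logarithms of units, that is, of $\Z_p$. Hence $L=F_\infty$.

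Thus the unramified Iwasawa module of $F_\infty$ has trivial coinvariants, and it vanishes by Nakayama's lemma. It surjects onto the $p$-class group of each layer, since $F_\infty/F$ is totally ramified above $p$.
\end{proof}

\subsection{Modular forms}

For a $q$-series $\Theta$ with algebraic coefficients, let $v_p(\Theta)$ be the infimum of their valuations.

\begin{thmII}[{\cite[VII, \S3, in particular Corollaire 3.12]{DRa}}]
Let $\Theta\neq0$ be a modular form of integral weight on $\Gamma(N)$ with Fourier coefficients in $\Q(\mu_N)$. Let $\gamma\in\SL_2(\Z)$ be congruent to $1$ modulo the $p$-part of $N$. Then $\Theta|\gamma$ has coefficients in $\Q(\mu_N)$, and $v_p(\Theta|\gamma)=v_p(\Theta)>-\infty$.
\end{thmII}

We also need special cases of two modularity theorems.

\begin{thmIII}[{\cite[Theorem 3]{FLS}, \cite[Theorem 3.5.5]{Kis}}]
Let $F$ be a totally real field in which $p\ge5$ splits completely. Let $E/F$ be an elliptic curve with good ordinary reduction above $p$, such that $G_F$ acts on $E[3]$ and $E[p]$ through the full groups $\GL_2(\F_3)$ and $\GL_2(\F_p)$. Then $E$ is modular.

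Moreover, let $\rho:G_F\to\GL_2(\Z_p)$ be a finitely ramified lift of $E[p]$ which has cyclotomic determinant and is flat above $p$. Then $\rho$ is attached to a Hilbert cusp form of parallel weight $2$.
\end{thmIII}

\section{Modular forms attached to real-rooted polynomials}

Throughout this section, $n\ge2$ and $k>n$ is even. In particular $k\ge4$. We put $\kappa=n/2+kd$.

\subsection{Cyclic pairs}

Let $V$ be the space of pairs $(X,v)$, where $X$ is an $n\times n$ matrix and $v$ is a column vector. The group $G=\GL_n$ acts by $g(X,v)=(gXg^{-1},gv)$. Put
\[
\Delta(X,v):=\det(v,Xv,\dots,X^{n-1}v),
\]
and call $(X,v)$ \emph{cyclic} if $\Delta(X,v)\ne0$. Let $f_X$ be the characteristic polynomial of $X$.

For a monic polynomial $f$ of degree $n$, let $\xi_f$ be the pair formed by multiplication by $x$ modulo $f$ and the vector $1$, written in the basis $1,x,\dots,x^{n-1}$. The map $(g,f)\mapsto g\xi_f$ is an isomorphism onto the variety of cyclic pairs. Its inverse is given by
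\begin{equation}\label{inv}
g=(v,Xv,\dots,X^{n-1}v),\qquad f=f_X .
\end{equation}
For a place $r$ of $\Q$ and a Schwartz--Bruhat function $\phi_r$ on $V(\Q_r)$, put
\[
O_r(f,\phi_r):=\int_{G(\Q_r)}\phi_r(g\xi_f)\,|\det g|_r^k\,dg .
\]
Unless otherwise stated, $G(\Z_r)$ has volume $1$.

\begin{lem}\label{orb}
{\rm(i)} Let $\bigotimes\phi_r$ be a Schwartz--Bruhat function on $V(\A)$. Then $\sum_f\prod_rO_r(f,|\phi_r|)$ converges, where $f$ runs over the monic rational polynomials of degree $n$. The product over the finite places is bounded in $f$.

{\rm(ii)} Let $\phi_r$ be the characteristic function of $V(\Z_r)$. Let $f\in\Z_r[x]$ be separable, and let $\zeta_r(s)$ be the local zeta factor of $\Q_r[x]/(f)$. Then $O_r(f,\phi_r)/\zeta_r(k)$ lies in $\Z[1/r]$. It equals $1$ if $r\nmid\disc f$.
\end{lem}

\begin{proof}
(i) By \eqref{inv}, $g$ and $f$ are polynomial functions of $g\xi_f$. So they have bounded denominators on the support of the finite part. The integral over the finite adeles is therefore at most a constant times $\zeta(k)\zeta(k-1)\cdots\zeta(k-n+1)$.

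For the same reason, $\phi_\infty(g\xi_f)$ decays faster than any power of $(1+|g|)(1+|f|)$. The measure $|\det g|^kdg$ is $|\det g|^{k-n}$ times Lebesgue measure. This proves (i).

(ii) Put $R=\Z_r[x]/(f)$. The integral is $\sum[L:R]^{-k}$, taken over the $R$-stable lattices $L\ni1$ in $R\otimes\Q_r$. If $R$ is maximal, this is $\zeta_r(k)$.

In general, choose uniformizers $\varpi_1,\dots,\varpi_s$ of the field factors, with residue fields of orders $r_1,\dots,r_s$. The group of elements $\varpi^m=(\varpi_i^{m_i})$, $m\in\Z^s$, acts freely on the $R$-stable lattices, with finitely many orbits. The orbit of $L$ contributes a power of $r$ times
\[
\sum_{m:\ \varpi^m\in L}\ \prod_i r_i^{-km_i}.
\]
The $m_i$ that occur are bounded below, and the condition $\varpi^m\in L$ does not depend on $m_i$ once $m_i$ is large. Multiplying by $\prod(1-r_i^{-k})$ therefore gives an element of $\Z[1/r]$.
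\end{proof}

\subsection{The test function at infinity}

Let $\mathcal P$ be the space of functions $P(X)e^{-2\pi|X|^2}$ on $\Mat_n(\R)$, with $P$ a polynomial. Put
\[
\square=\sum_{i,j}\frac{\partial^2}{\partial X_{ij}\partial X_{ji}},\qquad
\mathcal H=2\pi\tr X^2-\frac{\square}{8\pi}.
\]
The Hermite functions form a basis of $\mathcal P$ consisting of eigenvectors of $\mathcal H$. The eigenvalue is the weight in the Weil representation attached to the quadratic form $\tr X^2$. Let $\mathcal P_\kappa$ be the eigenspace for $\kappa$.

\begin{prop}\label{arch}
There is $\phi_\infty\in\mathcal P_\kappa\otimes C_c^\infty(\R^n)$ such that, for every separable $f$,
\[
O_\infty(f,\phi_\infty)=
\begin{cases}
(\disc f)^{k-1/2}e^{-2\pi s_2(f)}&\text{if all roots of $f$ are real},\\
0&\text{otherwise}.
\end{cases}
\]
\end{prop}

\begin{proof}
Let $e_1$ be the first basis vector. Put $\delta(X)=\Delta(X,e_1)$ and $\delta'(X)=\delta({}^tX)$. Embed $H=\GL_{n-1}(\R)$ in $G(\R)$ by $h\mapsto\diag(1,h)$, and let $K=\mathrm O(n-1)\subset H$. Conjugation by $h$ multiplies $\delta$ by $\det h$ and $\delta'$ by $(\det h)^{-1}$.

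\smallskip
(I) \emph{A determinant.} For $S\in\Sym_n$, let $J(S)$ be the determinant of the map
\[
\Sym_{n-1}\to\Alt_n,\qquad Z\mapsto[Z,S].
\]
Both spaces have dimension $d$. We claim that $J=\pm\delta$, with a constant sign.

An element $u\in K$ has determinant $(\det u)^n$ on $\Sym_{n-1}$ and $(\det u)^{n-1}$ on $\Alt_n$. So conjugation by $u$ multiplies both $J$ and $\delta$ by $\det u$, and we may assume that $S$ is tridiagonal. Let $b_1,\dots,b_{n-1}$ be its subdiagonal entries. Then $\delta(S)=\prod b_i^{n-i}$.

For $i<j$, the $(i,j)$ entry of $[Z,S]$ is $-b_iZ_{i+1,j}$ plus a combination of entries $Z_{ab}$ with $a\le i$ and $a\le b$. The map is thus triangular, and the claim follows.

\smallskip
(II) \emph{A Thom form.} Consider the Euclidean bundle $\Alt_n\times_KH$ on the symmetric space $K\backslash H$, with its invariant connection. Its rank $d$ equals the dimension of the base. Each $X\in\Mat_n(\R)$ defines a section $s_X(h)=(hXh^{-1})_-$. Writing $Y=hXh^{-1}$, the covariant derivative of $s_X$ at $h$ is $Z\mapsto[Z,Y_+]$.

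Let $U(s)$ be the pullback by a section $s$ of the Mathai--Quillen Thom form (\cite{MQ}, \cite[\S1.6]{BGV}), suitably scaled. It has the following properties.
\begin{itemize}
\item $U(s)$ is $e^{-4\pi|s|^2}$ times a universal polynomial in $\nabla s$ and the curvature. Its term of top degree in $\nabla s$ is $c\det\nabla s$.
\item $\frac{d}{dt}U(ts)$ is the exterior derivative of $e^{-4\pi t^2|s|^2}$ times a universal polynomial in $t$, $s$, $\nabla s$ and the curvature.
\end{itemize}
By invariance, $U(s_X)=\psi(hXh^{-1})\,\mathrm{vol}$ for $\det h>0$. Here $\psi(Y)$ is a polynomial times $e^{-4\pi|Y_-|^2}$, and $\psi(uYu^{-1})=\det u\cdot\psi(Y)$ for $u\in K$.

Suppose that $\delta(X)\delta'(X)\ne0$. We have $|Y|^2=\tr X^2+2|s_X(h)|^2$ and
\[
h\,(e_1,Xe_1,\dots,X^{n-1}e_1)=(e_1,Ye_1,\dots,Y^{n-1}e_1).
\]
The analogous identity holds for ${}^th^{-1}$, ${}^tX$ and ${}^tY$. So $|h|$, $|h^{-1}|$ and $|\nabla s_X|$ are bounded by polynomials in $|s_X(h)|$. Stokes' theorem therefore applies, and $\int U(ts_X)$ is independent of $t>0$.

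The section $s_X$ has at most one zero. Indeed, suppose that $S$ and $hSh^{-1}$ are symmetric and $\delta(S)\ne0$. Then ${}^thh$ commutes with $S$ and fixes the cyclic vector $e_1$, so $h\in K$. By (I), a zero is non-degenerate, with index $\pm\sgn\delta(X)$. Letting $t\to\infty$, we obtain
\[
\int_H(\psi\cdot\sgn\delta)(hXh^{-1})\,dh=
\begin{cases}
c&\text{if the $H$-orbit of $X$ meets $\Sym_n$},\\
0&\text{otherwise},
\end{cases}
\]
with $c$ independent of $X$.

The group $H$ acts freely and properly on $\{\delta\delta'\ne0\}$ and preserves $dX$. Over this set, the map $H\times_K\Sym_n\to\Mat_n(\R)$ is injective, with Jacobian $c|J|=c|\delta|$. Hence
\begin{equation}\label{loc}
\int_{\Mat_n(\R)}\Psi\,\psi\,\sgn\delta\;dX=c\int_{\Sym_n}\Psi\,|\delta|\,dS
\end{equation}
for every $H$-invariant function $\Psi$ for which the left side converges absolutely.

\smallskip
(III) \emph{Push-forward.} For $\varphi\in\mathcal P$, define a distribution $m(\varphi)$ on the set of separable monic real polynomials by
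\[
\langle m(\varphi),\Phi\rangle=\int\Phi(f_X)\,\varphi(X)\,|\delta(X)|^{k-1}dX .
\]
Put $\varphi_0=(\delta')^{k-1}\psi\,e^{-2\pi\tr X^2}\in\mathcal P$. Apply \eqref{loc} to
\[
\Psi=\Phi(f_X)(\delta\delta')^{k-1}e^{-2\pi\tr X^2},
\]
noting that $\delta^{k-1}\sgn\delta=|\delta|^{k-1}$.

Write $S=u\diag(\lambda)u^{-1}$ with $u\in\mathrm O(n)$, and put $\Pi(\lambda)=\prod_{i<j}(\lambda_i-\lambda_j)$. Then $dS=c|\Pi|\,d\lambda\,du$ and $\delta(S)=\delta'(S)=\pm\Pi(\lambda)\prod_i(u^{-1}e_1)_i$. Regarding $\Phi$ as a function of the roots, we get
\begin{equation}\label{push}
\langle m(\varphi_0),\Phi\rangle=c\int_{\R^n}\Phi(\lambda)\,\Pi(\lambda)^{2k}e^{-2\pi|\lambda|^2}d\lambda .
\end{equation}

\smallskip
(IV) \emph{The weight.} We use a radial part formula of a well-known type (cf.\ \cite{EG}):
\begin{equation}\label{rad}
\square\bigl(\Phi\,|\delta|^{k-1}\bigr)=(\mathcal L\Phi)\,|\delta|^{k-1},\qquad
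\mathcal L=\sum_i\partial_i^2+2k\sum_{i<j}\frac{\partial_i-\partial_j}{\lambda_i-\lambda_j}.
\end{equation}
Since $|\delta|^{k-1}$ is of class $C^2$, it suffices to prove this where $\delta\ne0$. There it is an algebraic identity of differential operators, which we may check over $\mathbb C$.

The polynomial $\square\delta^{k-1}$ transforms like $\delta^{k-1}$ under the stabilizer of $e_1$ in $G$. By \eqref{inv}, it is $\delta^{k-1}$ times a polynomial in the coefficients of $f_X$. Comparing degrees shows that it vanishes.

Put $\mathcal E=\sum_{i<j}(\partial_i-\partial_j)/(\lambda_i-\lambda_j)$. The classical formula for invariant functions is $\square\Phi=(\sum\partial_i^2+2\mathcal E)\Phi$. The gradient of $\Phi$ for the trace form commutes with $X$ and has eigenvalues $\partial_i\Phi$. So the derivative of $\delta$ along it is $\delta\cdot\mathcal E\Phi$. The Leibniz rule now gives \eqref{rad}.

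The operator $\mathcal L$ is symmetric for $\Pi^{2k}d\lambda$, and
\[
\bigl(2\pi|\lambda|^2-\mathcal L/8\pi\bigr)e^{-2\pi|\lambda|^2}=\kappa\,e^{-2\pi|\lambda|^2}.
\]
Integrating by parts and using \eqref{push} and \eqref{rad}, we find $m(\mathcal H^j\varphi_0)=\kappa^jm(\varphi_0)$ for all $j\ge0$. Hence the component $\varphi$ of $\varphi_0$ in $\mathcal P_\kappa$ satisfies $m(\varphi)=m(\varphi_0)$. Like $\varphi_0$, it is $K$-invariant.

\smallskip
(V) \emph{Conclusion.} Choose a non-zero function $\beta\ge0$ in $C_c^\infty(\R_{>0})$. Let $\phi_\infty$ be the $\mathrm O(n)$-invariant function with $\phi_\infty(X,te_1)=\varphi(X)\beta(t)$ for $t>0$. It lies in $\mathcal P_\kappa\otimes C_c^\infty(\R^n)$.

The invariant form $dX\,dv/\Delta$ equals $dg\,df$ times a polynomial in $f$ with no complex zero, hence times a constant. Therefore
\[
\int\Phi(f)\,O_\infty(f,\phi_\infty)\,df=c\,\langle m(\varphi),\Phi\rangle .
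\]
We have $df=|\Pi|\,d\lambda$, and $O_\infty(f,\phi_\infty)$ is continuous in $f$. The proposition follows from \eqref{push} after rescaling $\phi_\infty$.
\end{proof}

\subsection{Modularity}

Let $\ell$ be an odd prime, and let $S$ be a finite set of primes with $2\in S$ and $\ell\notin S$. Let $\phi=\bigotimes_{r<\infty}\phi_r$ be a Schwartz--Bruhat function such that:
\begin{itemize}
\item $\phi_r$ is the characteristic function of $V(\Z_r)$ for $r\notin S\cup\{\ell\}$;
\item for some $r\in S$, the support of $\phi_r$ consists of cyclic pairs with separable characteristic polynomial.
\end{itemize}
Put
\[
\Theta(\tau;\phi):=\sum_f(\disc f)^{k-1/2}\prod_{r<\infty}O_r(f,\phi_r)\;q^{s_2(f)},
\]
where $f$ runs over the monic rational polynomials of degree $n$ with $n$ distinct real roots.

\begin{prop}\label{mod}
The square of $\Theta(\tau;\phi)$ is a modular form of weight $2\kappa$ on a principal congruence subgroup.

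Let $\gamma\in\SL_2(\Z)$ be sufficiently close to $1$ at the primes of $S$ and to $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ at $\ell$. Then $\Theta(\,\cdot\,;\phi)|_\kappa\gamma$ is a root of unity times $\Theta(\,\cdot\,;\widehat\phi)$. Here $\widehat\phi$ is obtained from $\phi$ by the Fourier transform in $X$ at $\ell$, with kernel $\psi_\ell(\tr XY)$ for a certain additive character $\psi_\ell$ of conductor $\Z_\ell$.
\end{prop}

\begin{proof}
For $\tau=x+\sqrt{-1}y$, put
\[
\phi_\tau(X,v)=y^{n^2/4-\kappa/2}\,e(x\tr X^2)\,\phi_\infty(\sqrt y\,X,v).
\]
Replacing $X$ by $\sqrt yX$ multiplies $\Delta$ by $y^{d/2}$ and the discriminant by $y^d$. We have
\[
n^2/4-\kappa/2-kd/2+d(k-1/2)=0 .
\]
So, for separable $f$, Proposition \ref{arch} gives $O_\infty(f,\phi_\tau)=(\disc f)^{k-1/2}q^{s_2(f)}$ if $f$ is real-rooted, and $0$ otherwise.

The group $G(\Q)$ acts simply transitively on the rational cyclic pairs with a given characteristic polynomial. By Lemma \ref{orb}(i), we may therefore unfold to obtain
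\[
\Theta(\tau;\phi)=\int_{G(\A)/G(\Q)}\ \sum_{\xi\in V(\Q)}(\phi_\tau\otimes\phi)(g\xi)\;|\det g|^k\,dg .
\]
For fixed $g$ and $v$, the sum over $X$ is a theta series of weight $\kappa$ for the form $\tr X^2$. Conjugation by $g$ preserves this form, so it commutes with the Weil representation. The asserted transformation laws thus hold for the integrand, with multipliers independent of $g$, and hence for $\Theta$.

By Lemma \ref{orb}(i), the coefficients of $\Theta$ grow polynomially. So $\Theta$ is holomorphic at all cusps.
\end{proof}

\subsection{The test function at $\ell$}

The next function is modelled on the affine generic characters of \cite{GR}.

A \emph{chain} in an $n$-dimensional $\Q_\ell$-vector space is a sequence of lattices $(L_i)_{i\in\Z}$ with $[L_i:L_{i+1}]=\ell$ and $L_{i+n}=\ell L_i$. Fix a chain $(\Lambda_i)$ with $\Lambda_0=\Z_\ell^n$. From now on, its stabilizer in $G(\Q_\ell)$ is given volume $1$. Put
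\[
\gi_j=\{X\mid X\Lambda_i\subset\Lambda_{i+j}\text{ for all }i\}.
\]
The dual of $\gi_j$ for the trace form is $\gi_{1-n-j}$.

Let $\eta$ be the characteristic function of
\[
\{Y\in\gi_{-n-1}\mid\ell^{n+1}\det Y\equiv1\bmod\ell\}.
\]
In the natural coordinates $(y_i)$ on $\gi_{-n-1}/\gi_{-n}\simeq\F_\ell^n$, this set is defined by $\prod y_i=\pm1$, for a fixed sign.

Hence $\widehat\eta$ is a power of $\ell$ times a function $w$ supported on $\gi_1$. For $X\in\gi_1$, let $x_i$ ($i\bmod n$) be the induced maps $\Lambda_i/\Lambda_{i+1}\to\Lambda_{i+1}/\Lambda_{i+2}$. Then
\[
w(X)=\sum_{\prod y_i=\pm1}\psi_\ell\Bigl(\ell^{-1}\sum_i x_iy_i\Bigr).
\]
If exactly $z\ge1$ of the $x_i$ vanish, we may eliminate one of the corresponding $y_i$, and we find
\begin{equation}\label{w}
w(X)=(-1)^{n-z}(\ell-1)^{z-1}.
\end{equation}

Let $\mathbf 1$ be the characteristic function of $\Lambda_0\setminus\Lambda_1$. Put $\phi_\ell=\eta\otimes\mathbf 1$ and $\phi_\ell'=w\otimes\mathbf 1$.

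\begin{lem}\label{ell}
{\rm(i)} If $O_\ell(f,\phi_\ell)\ne0$, then $\Q_\ell[x]/(f)$ is a totally ramified field of degree $n$, and $O_\ell(f,\phi_\ell)$ is a power of $\ell$.

{\rm(ii)} If $f_0=xg(x)$, where $g$ is an Eisenstein polynomial of degree $n-1$, then
\[
O_\ell(f_0,\phi'_\ell)=(-1)^n(\ell^{1-k}-1).
\]
\end{lem}

\begin{proof}
Both integrals are sums over the chains $(L_i)$ in $\Q_\ell[x]/(f)$ with $1\in L_0\setminus L_1$. A chain contributes the value of $\eta$ (or $w$) at multiplication by $x$, times $[L_0:R]^{-k}$. Here $R$ is the $\Z_\ell$-span of $1,x,\dots,x^{n-1}$, and the index is the generalized one.

(i) A contributing chain satisfies $(\ell x)^{-1}L_i=L_{i+1}$. So $(\ell x)^{-1}$ is a uniformizer of a totally ramified field of degree $n$, and the $L_i$ are its fractional ideals. The condition $1\in L_0\setminus L_1$ determines the indexing. Thus the sum has one term.

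(ii) Put $m=n-1$. The algebra is $F'_\ell\times\Q_\ell$, where $F'_\ell$ is totally ramified of degree $m$ with maximal ideal $\gl=(\varpi)$, and $x=(\varpi,0)$. Put $L(a,b)=\gl^a\times\ell^b\Z_\ell$. The ring $R$ has index $\ell$ in $L(0,0)$, and its maximal ideal is $L(1,1)$.

It follows that an $R$-stable lattice is of one of two kinds. Either it is some $L(a,b)$, or it is one of the $\ell-1$ lattices $L(a,b;u)$ which correspond to the non-coordinate lines $u$ in $L(a,b)/L(a+1,b+1)$. The stable sublattices of index $\ell$ in $L(a,b)$ are $L(a+1,b)$, $L(a,b+1)$ and the $L(a,b;u)$. The only one in $L(a,b;u)$ is $L(a+1,b+1)$.

Since $x$ is topologically nilpotent, we have $xL_i\subset L_{i+1}$ for all $i$ if and only if all the $L_i$ are stable. Also $\ell L(a,b)=L(a+m,b+1)$. So, up to indexing, such a chain is a path in $\Z^2$ invariant under translation by $(m,1)$. All steps in a period are horizontal, except for one of the following:
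\begin{align*}
\mathcal S_a:&\quad L(a,0)\supset L(a,1),\\
\mathcal D_{a,u}:&\quad L(a,0)\supset L(a,0;u)\supset L(a+1,1)\qquad(a\in\Z).
\end{align*}

We have $xL(a,b)=xL(a,b;u)=\gl^{a+1}\times0$. Hence $xL_i\subset L_{i+2}$ exactly when $(L_i,L_{i+2})$ has the form $(L(a,b),L(a+1,b+1))$. This happens twice per period in $\mathcal S_a$ and once per period in $\mathcal D_{a,u}$. By \eqref{w}, the weights of these chains are $(-1)^n(\ell-1)$ and $-(-1)^n$ respectively.

In each chain, $L_0$ is the smallest member containing $1$. We have $1\in L(a,b)$ if and only if $a,b\le0$. We have $1\in L(a,b;u)$ if and only if $a,b<0$ or $L(a,b;u)=R$. There are three cases.
\begin{itemize}
\item If $a<0$, then $L_0=L(a,0)$ for both $\mathcal D_{a,u}$ and $\mathcal S_a$.
\item If $a>0$, then $\mathcal D_{a,u}$ and $\mathcal S_{a+1}$ have the same $L_0$. Indeed, they differ only in that each $L(a+jm,j;u')$ is replaced by $L(a+jm+1,j)$. Either of these contains $1$ exactly when $a+jm<0$, and then the next member also contains $1$.
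\item The chains $\mathcal S_0$, $\mathcal S_1$ and $\ell-2$ of the chains $\mathcal D_{0,u}$ have $L_0=L(0,0)$. The remaining chain $\mathcal D_{0,u}$ has $L_0=R$.
\end{itemize}
The sum converges absolutely, and the terms in each of the first two cases cancel. What remains is
\[
(-1)^n\bigl(2(\ell-1)\ell^{-k}-(\ell-2)\ell^{-k}-1\bigr)=(-1)^n(\ell^{1-k}-1).\qedhere
\]
\end{proof}

\section{Main results}

\subsection{The real subfield}

In this subsection $p$ is any prime. The following proposition raises the degree by one.

\begin{prop}\label{merge}
Let $n\ge2$, let $k>n$ be even, and let $\ell\ne p$ be an odd prime. Let $F'$ be a totally real field of degree $n-1$ in which $\ell$ is totally ramified. Let $S_0$ be a finite set of primes not containing $\ell$. Then there is a totally real field $F$ of degree $n$ such that:
\begin{enumerate}
\item[(i)] $\ell$ is totally ramified in $F$;
\item[(ii)] $F\otimes\Q_r\simeq(F'\times\Q)\otimes\Q_r$ for all $r\in S_0$;
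\item[(iii)] $v_p(Z_k(F))\le v_p(Z_k(F'))+v_p(Z_k(\Q))+v_p(1-\ell^{k-1})$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $g$ be the minimal polynomial of an integer of $F'$ which is a uniformizer above $\ell$, and put $f_0=xg$. Let $S$ consist of $2$, $p$, the primes in $S_0$, and the primes other than $\ell$ which divide $\disc f_0$.

For each $r\in S$, choose a compact open neighbourhood $U_r$ of $f_0$ among the monic polynomials of degree $n$ over $\Z_r$. By Krasner's lemma, we may assume that $v_r(\disc f)$ and the isomorphism class of $\Q_r[x]/(f)$ are constant on $U_r$. Only finitely many monic real-rooted $f\in\Z[x]$ of degree $n$ satisfy $s_2(f)=s_2(f_0)$. We shrink $U_p$ so that $f_0$ is the only one of them in $U_p$.

For $r\in S$, let $\phi_r$ be the characteristic function of $\{u\xi_f\mid u\in G(\Z_r),\,f\in U_r\}$. Then $O_r(f,\phi_r)$ is the characteristic function of $U_r$. Let $\Theta$ and $\Theta'$ be the series of \S3.3 formed with $\phi_\ell$ and with $\phi_\ell'$ at $\ell$.

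Let $f$ contribute to either series, and put $A=\Q[x]/(f)$. Then $\disc f=m_f^2D_A$, where $m_f\in\Q_{>0}$ and $v_p(m_f)$ is independent of $f$. The Euler factors of $\zeta_A$ at $S$ are also independent of $f$. By the functional equation, the ratio $D_A^{k-1/2}\zeta_A(k)/\zeta_A(1-k)$ depends only on $n$ and $k$. So Lemma \ref{orb}(ii) gives a constant $C\ne0$ such that
\begin{equation}\label{coef}
(\disc f)^{k-1/2}\prod_{r\ne\ell,\infty}O_r(f,\phi_r)=C\,u(f)\,Z_k(A),
\end{equation}
where $u(f)\in\Z_{(p)}$ and $u(f_0)\in\Z_{(p)}^\times$.

By Lemma \ref{ell}(i), every algebra $A$ contributing to $\Theta$ is a totally real field satisfying (i) and (ii). The coefficients of $\Theta/C$ are finite $\Z_{(p)}$-linear combinations of the corresponding numbers $Z_k(A)$.

Every $f$ contributing to $\Theta'$ lies in $\Z[x]$. So the coefficient of $q^{s_2(f_0)}$ in $\Theta'/C$ comes from $f_0$ alone. By \eqref{coef} and Lemma \ref{ell}(ii), it is a $p$-adic unit times
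\[
Z_k(F')\,Z_k(\Q)\,(1-\ell^{k-1}).
\]

Choose $\gamma$ as in Proposition \ref{mod}, and apply Theorem II to $(\Theta/C)^2$. This gives $v_p(\Theta/C)=v_p(\Theta'/C)$. Hence some field contributing to $\Theta$ satisfies (iii).
\end{proof}

\begin{thm}\label{real}
For every prime $p$ and every $n\ge2$, there are infinitely many $p$-minimal fields of degree $n$ whose Galois closure has group $\mathfrak S_n$.
\end{thm}

\begin{proof}
Let $\ell$ be admissible and put $k=(p-1)p^{2n}$. The von Staudt--Clausen theorem gives $v_p(Z_k(\Q))=v_p(2)$. We also have $v_p(1-\ell^{k-1})=v_p(2)$.

Starting from $F_1=\Q$, we construct totally real fields $F_j$ of degree $j\le n$ with the following properties: $p$ splits completely, $\ell$ is totally ramified, the Galois group is $\mathfrak S_j$, and
\[
v_p(Z_k(F_j))\le(2j-1)v_p(2).
\]
Given $F_{j-1}$, apply Proposition \ref{merge} in degree $j$ with $p\in S_0$. If $j\ge3$, also put in $S_0$ two unramified primes whose Frobenius elements for $F_{j-1}$ are a $(j-1)$-cycle and a transposition. The Galois group of the resulting field $F_j$ is transitive and contains a $(j-1)$-cycle and a transposition. So it is $\mathfrak S_j$. The other properties follow from (i)--(iii).

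By Lemma \ref{crit}, $F_n$ is $p$-minimal. It is ramified at $\ell$, and there are infinitely many admissible $\ell$.
\end{proof}

\subsection{The quadratic extension}

\begin{thm}\label{cm}
Let $F$ be a totally real field. Let $p\ge5$ and $r\ne p$ be primes which split completely in $F$, and let $v_0$ be a prime of $F$ above $r$. Let $P$ be the set of primes of $F$ above $pr$ other than $v_0$. Then there is a CM quadratic extension $M/F$ such that all primes in $P$ split, $v_0$ does not split, and $p\nmid h_M/h_F$.
\end{thm}

\begin{proof}
(I) \emph{A residual representation.} Fix a third prime $r'$ which splits completely in $F$. Choose an elliptic curve $E/\Q$ such that:
\begin{itemize}
\item its discriminant $N$ is squarefree, divisible by $rr'$, and prime to $pD_F$;
\item $a_p(E)=2$;
\item $G_F$ acts on $E[3]$ and $E[p]$ through the full linear groups.
\end{itemize}
The first two conditions hold for a positive proportion of integral Weierstrass equations \cite{CS}. By Hilbert's irreducibility theorem, the third fails only on a thin set. So $E$ exists.

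Let $\bar\rho:G_F\to\GL_2(\F_p)$ be the representation on $E[p]$. It is ramified at every prime dividing $N$. Put $W=\mathrm{ad}^0\bar\rho$, and let $\varepsilon$ be the $p$-adic cyclotomic character.

\smallskip
(II) \emph{A rigid deformation problem.} This step follows \cite{Ram,KR,Tay}. Call a prime $\gq\nmid pN$ \emph{auxiliary} if $\bar\rho(\mathrm{Frob}_\gq)$ is conjugate to $\diag(2,1)$. Then $N\gq\equiv2\not\equiv\pm1\pmod p$.

For a finite set $Q$ of auxiliary primes, let $R_Q$ be the universal ring for the deformations of $\bar\rho$ which
\begin{itemize}
\item have determinant $\varepsilon$ and are unramified outside $pN$ and $Q$;
\item are flat above $p$;
\item have the form $\chi_v\otimes\left(\begin{smallmatrix}\varepsilon&*\\0&1\end{smallmatrix}\right)$ at each $v\mid N$ and each $v\in Q$.
\end{itemize}
Here $\chi_v=1$ for $v\in Q$. For $v\mid N$, $\chi_v$ is the unramified character of order at most $2$ determined by $E$.

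These local conditions are formally smooth. Their tangent spaces in $H^1(F_v,W)$ have dimension $h^0(F_v,W)+1$ for $v\mid p$, and $h^0(F_v,W)$ otherwise. For $v\in Q$, the space $H^1(F_v,W)$ is a plane, and the tangent space is complementary to the unramified line. For these facts, see \cite[Chapter 2]{DDT} and \cite[\S1]{Tay}.

Let $\Sel_Q\subset H^1(F,W)$ and $\Sel_Q^*\subset H^1(F,W(1))$ be the Selmer group and its dual. In the Greenberg--Wiles formula, each prime above $p$ contributes $+1$ and each real place contributes $-1$. So the two groups have the same dimension.

Suppose that they contain non-zero classes $\alpha$ and $\beta$. The group $\GL_2(\F_p)$ has no $H^1$ with coefficients in $W$ or in $W(1)$. Indeed, $H^1$ of the upper unipotent subgroup is a line, on which $\diag(a,b)$ acts by $(b/a)^2$ or by $b^3/a$ respectively, and both characters are non-trivial.

The modules $W$ and $W(1)$ are irreducible, and they have different central characters. Hence $(\alpha,\beta)$ maps $\ker\bar\rho$ onto $W\oplus W(1)$. The element $\diag(2,1)$ has one-dimensional coinvariants on each module. By Chebotarev's theorem, there is an auxiliary prime $\gq\notin Q$ at which both $\alpha$ and $\beta$ are non-zero.

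Since $\beta$ is non-zero at $\gq$, global duality shows that dropping the condition at $\gq$ does not enlarge $\Sel_Q$. Thus $\Sel_{Q\cup\{\gq\}}$ consists of the classes in $\Sel_Q$ which vanish at $\gq$, and it does not contain $\alpha$. Repeating this, we find $Q$ with $\Sel_Q=\Sel_Q^*=0$. Then $R_Q=\Z_p$.

By Theorem III, the universal deformation comes from a cuspidal representation $\pi$ of parallel weight $2$ with trivial central character. We now use local--global compatibility. At $v\mid N$ and at $v\in Q$, the component $\pi_v$ is an unramified twist of the Steinberg representation. It cannot be unramified at $v\in Q$, because the Satake parameters of a generic representation do not have ratio $Nv$. At all other primes $\pi$ is unramified, and its Hecke eigenvalues above $p$ are congruent to $2$.

\smallskip
(III) \emph{A unit trace.} Let $B/F$ be the totally definite quaternion algebra ramified at the primes in $Q$, at $v_0$ and, if parity requires it, at one prime above $r'$. Put $\mathcal G=B^\times/F^\times$. Let $U\subset\mathcal G(\A_{F,\mathrm{fin}})$ be the compact open subgroup given by an Eichler order whose level is the product of the remaining primes dividing $pN$.

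Let $\mathcal M$ be the module of $\Z_p$-valued functions on the finite set $\mathcal G(F)\backslash\mathcal G(\A_{F,\mathrm{fin}})/U$. Let $\mathbb T$ be the commutative $\Z_p$-algebra generated by the operators $T_v$ for $v\nmid pN$, $v\notin Q$, and $U_v$ for $v\in P$.

By the Jacquet--Langlands correspondence, $\pi$ gives an eigenvector with $U_v$-eigenvalue congruent to $2$ for $v\mid p$, and equal to $\pm1$ for the other $v\in P$. Let $\mathbf e\in\mathbb T$ be the idempotent of the associated maximal ideal. We claim that $\mathbf e\mathcal M$ has rank one.

Let $\pi'$ contribute to $\mathbf e\mathcal M$. It is infinite-dimensional because $\bar\rho$ is irreducible, and its Galois representation lifts $\bar\rho$.
\begin{itemize}
\item At $v\in Q$ and $v\mid N$, it corresponds to an unramified twist of the Steinberg representation, because $B$ or $\bar\rho$ ramifies there. The twisting character is determined by $\bar\rho$.
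\item At $v\mid p$, it is unramified, since a Steinberg component would have $U_v$-eigenvalue $\pm1\not\equiv2$. Exactly one of its two $U_v$-eigenvalues is a unit.
\end{itemize}
So $\pi'$ contributes one dimension and defines a point of $R_Q=\Z_p$. Strong multiplicity one gives $\pi'=\pi$, which proves the claim.

Put $\mathbf U=\prod_{v\in P}U_v$. Then $\tr(\mathbf e\mathbf U\mid\mathcal M)$ is a unit. Hence there is a double coset $\Omega$ of $U$ whose trace on $\mathcal M$ is a unit, and whose component at each $v\in P$ is the Iwahori double coset of $\diag(\varpi_v^j,1)$ for some $j\ge1$.

\smallskip
(IV) \emph{The trace formula.} We have
\[
\tr(\Omega\mid\mathcal M)=\sum_{y\in\mathcal G(F)\backslash\mathcal G(\A_{F,\mathrm{fin}})/U}
\frac{\#(\mathcal G(F)\cap y\Omega y^{-1})}{\#(\mathcal G(F)\cap yUy^{-1})}.
\]
Let $\gamma\in B^\times$ represent an element counted in a numerator. For $v\in P$, the eigenvalues of $\gamma$ have different valuations at $v$. So $M=F(\gamma)$ is a CM quadratic extension in which all primes in $P$ split. The prime $v_0$ does not split, because $B$ ramifies there. Since $\tr\gamma\ne0$, the centralizer of $\gamma$ in $\mathcal G$ is the torus $T=M^\times/F^\times$.

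Group the terms first by the conjugacy class of $\gamma$, and then by the $T(\A_{F,\mathrm{fin}})$-orbit of $yU$. The trace becomes a finite sum of terms
\[
\frac{\#\bigl(T(F)\backslash T(\A_{F,\mathrm{fin}})/C\bigr)}{\#(T(F)\cap C)},\qquad
C=T(\A_{F,\mathrm{fin}})\cap yUy^{-1}.
\]
The group $T(F)$ is isomorphic to the group of elements of norm $1$ in $M$, and $\mu_p\not\subset M$. So the denominator is prime to $p$.

The group in the numerator surjects onto the analogous quotient for the maximal compact subgroup of $T(\A_{F,\mathrm{fin}})$. That quotient is the cokernel of $\mathrm{Cl}(F)\to\mathrm{Cl}(M)$ modulo a $2$-group. So the numerator is divisible by the $p$-part of $h_M/h_F$.

Since the trace is a unit, at least one of these fields $M$ satisfies $p\nmid h_M/h_F$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $F$ be one of the fields of Theorem \ref{real}. Choose a prime $r\ne p$ which splits completely in $F$, and let $M$ be given by Theorem \ref{cm}. Different fields $F$ give different fields $M$.

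(i) The prime $p$ splits completely in $M$. The Galois group of the closure of $M$ is a subgroup of $\{\pm1\}^n\rtimes\mathfrak S_n$ which surjects onto $\mathfrak S_n$. A decomposition group at $r$ is generated by the change of a single sign. So the Galois group is the whole group.

(ii) Both $h_F$ and $h_M/h_F$ are prime to $p$.

(iii) By (ii) and class field theory, the abelianization of $G_p(M)$ is $(p\Z_p)^{2n}$ modulo the span of the logarithms of units. Since $F$ is $p$-minimal, the units of $F$ already span a direct summand of rank $n-1$. So $\dim H^1(G_p(M),\F_p)\le n+1$. The Euler characteristic formula gives
\[
\dim H^1(G_p(M),\F_p)-\dim H^2(G_p(M),\F_p)=n+1 .
\]
Hence $H^2$ vanishes, and $G_p(M)$ is free of rank $n+1$.

(iv) By (i), (ii) and Lemma \ref{layers}, the hypotheses of Fact \ref{fujii} are satisfied. \qed

\section{Appendix: the primes $2$ and $3$}

Theorem \ref{real} and Lemma \ref{layers} hold for every prime. For $p=2$, they give the following cases of Greenberg's conjecture for totally real fields.

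\begin{cor}
For every $n\ge2$, there are infinitely many totally real fields $F$ of degree $n$, with Galois group $\mathfrak S_n$, such that $2$ splits completely in $F$, $v_2(R_2(F))=2(n-1)$, and every layer of the cyclotomic $\Z_2$-extension of $F$ has odd class number.
\end{cor}

For $p=3$, the auxiliary primes of \S4.2 do not exist. The assertion on class numbers still holds, by reflection.

\begin{cor}
For every odd prime $p$ and every $n\ge2$, infinitely many CM fields of degree $2n$ have class number prime to $p$.
\end{cor}

\begin{proof}
By Theorem \ref{main}, we may assume that $p=3$. Let $F$ be $3$-minimal, and put $M=F(\mu_3)$. By class field theory, $F_\infty$ is the maximal abelian pro-$3$ extension of $F$ unramified outside $3$.

Let $\mathfrak a$ be an ideal of $M$ with $\mathfrak a^3=(\alpha)$. The field obtained from $M$ by adjoining a cube root of $\alpha/\bar\alpha$ is abelian over $F$, and it is unramified over $M$ outside $3$. So it lies in $MF_\infty$, and $\alpha/\bar\alpha\in\mu_3M^{\times3}$. Hence $\mathfrak a/\bar{\mathfrak a}$ is principal.

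The ideal $\mathfrak a\bar{\mathfrak a}$ is principal as well, because $3\nmid h_F$. Thus $\mathfrak a^2$ is principal, and so is $\mathfrak a$. This shows that $3\nmid h_M$.
\end{proof}

\begin{thebibliography}{Gre16}

\bibitem[BR]{BR} R. Barbulescu and J. Ray, \emph{Numerical verification of the Cohen--Lenstra--Martinet heuristics and of Greenberg's $p$-rationality conjecture}, arXiv:1706.04847.

\bibitem[BM]{BM} Y. Benmerieme and A. Movahhedi, \emph{Multi-quadratic $p$-rational number fields}, arXiv:2007.04864.

\bibitem[BGV]{BGV} N. Berline, E. Getzler and M. Vergne, \emph{Heat kernels and Dirac operators}, Springer, 1992.

\bibitem[Bru]{Bru} J. H. Bruinier, \emph{Nonvanishing modulo $\ell$ of Fourier coefficients of half-integral weight modular forms}, Duke Math. J. 98 (1999).

\bibitem[Bye]{Bye} D. Byeon, \emph{Indivisibility of class numbers and Iwasawa $\lambda$-invariants of real quadratic fields}, Compositio Math. 126 (2001).

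\bibitem[Coh]{Coh} H. Cohen, \emph{Sums involving the values at negative integers of $L$-functions of quadratic characters}, Math. Ann. 217 (1975).

\bibitem[Col]{Col} P. Colmez, \emph{R\'esidu en $s=1$ des fonctions z\^eta $p$-adiques}, Invent. Math. 91 (1988).

\bibitem[CS]{CS} J. Cremona and M. Sadek, \emph{Local and global densities for Weierstrass models of elliptic curves}, Math. Res. Lett. 30 (2023).

\bibitem[DDT]{DDT} H. Darmon, F. Diamond and R. Taylor, \emph{Fermat's last theorem}, Current Developments in Mathematics, 1995.

\bibitem[DRa]{DRa} P. Deligne and M. Rapoport, \emph{Les sch\'emas de modules de courbes elliptiques}, Lecture Notes in Math. 349, Springer, 1973.

\bibitem[DRi]{DRi} P. Deligne and K. Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent. Math. 59 (1980).

\bibitem[EG]{EG} P. Etingof and V. Ginzburg, \emph{Symplectic reflection algebras, Calogero--Moser space, and deformed Harish-Chandra homomorphism}, Invent. Math. 147 (2002).

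\bibitem[FLS]{FLS} N. Freitas, B. V. Le Hung and S. Siksek, \emph{Elliptic curves over real quadratic fields are modular}, Invent. Math. 201 (2015).

\bibitem[Fuj]{Fuj} S. Fujii, \emph{On Greenberg's generalized conjecture for CM-fields}, J. reine angew. Math. 731 (2017).

\bibitem[Gre01]{Gre01} R. Greenberg, \emph{Iwasawa theory---past and present}, Adv. Stud. Pure Math. 30 (2001).

\bibitem[Gre16]{Gre16} R. Greenberg, \emph{Galois representations with open image}, Ann. Math. Qu\'ebec 40 (2016).

\bibitem[GR]{GR} B. Gross and M. Reeder, \emph{Arithmetic invariants of discrete Langlands parameters}, Duke Math. J. 154 (2010).

\bibitem[Har]{Har} P. Hartung, \emph{Proof of the existence of infinitely many imaginary quadratic fields whose class number is not divisible by $3$}, J. Number Theory 6 (1974).

\bibitem[HSV]{HSV} W. Ho, A. Shankar and I. Varma, \emph{Odd degree number fields with odd class number}, Duke Math. J. 167 (2018).

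\bibitem[Hoa]{Hoa} T. Ho\`ang, \emph{Relative class numbers of CM extensions: valuation bounds and indivisibility}, arXiv:2611.36495.

\bibitem[JZ]{JZ} H. Jacquet and D. Zagier, \emph{Eisenstein series and the Selberg trace formula II}, Trans. Amer. Math. Soc. 300 (1987).

\bibitem[KR]{KR} C. Khare and R. Ramakrishna, \emph{Finiteness of Selmer groups and deformation rings}, Invent. Math. 154 (2003).

\bibitem[Kis]{Kis} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).

\bibitem[KM]{KM} S. Kudla and J. Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).

\bibitem[MQ]{MQ} V. Mathai and D. Quillen, \emph{Superconnections, Thom classes, and equivariant differential forms}, Topology 25 (1986).

\bibitem[MSY]{MSY} A. Mihatsch, S. Sankaran and T. Yang, \emph{Gaussian test functions and Jacquet--Rallis transfer}, preprint.

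\bibitem[Min]{Min} J. Minardi, \emph{Iwasawa modules for $\Z_p^d$-extensions of algebraic number fields}, Ph.D. thesis, University of Washington, 1986.

\bibitem[Nai]{Nai} H. Naito, \emph{Indivisibility of class numbers of totally imaginary quadratic extensions and their Iwasawa invariants}, J. Math. Soc. Japan 43 (1991).

\bibitem[Ono]{Ono} K. Ono, \emph{Indivisibility of class numbers of real quadratic fields}, Compositio Math. 119 (1999).

\bibitem[Ram]{Ram} R. Ramakrishna, \emph{Deforming Galois representations and the conjectures of Serre and Fontaine--Mazur}, Ann. of Math. 156 (2002).

\bibitem[Tay]{Tay} R. Taylor, \emph{On icosahedral Artin representations II}, Amer. J. Math. 125 (2003).

\bibitem[Wil]{Wil} A. Wiles, \emph{On class groups of imaginary quadratic fields}, J. London Math. Soc. 92 (2015).

\bibitem[Yun]{Yun} Z. Yun, \emph{Orbital integrals and Dedekind zeta functions}, in The legacy of Srinivasa Ramanujan, Ramanujan Math. Soc., 2013.

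\end{thebibliography}

\end{document}
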